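# Reductions of 2-dimensional de Rham representations of wild supercuspidal type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$. We calculate mod $p$ reductions of 2-dimensional de Rham representations of $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ whose type is wildly ramified, supercuspidal, and induced from $\mathbb Q_{p^2}$. The conductor and the distinct Hodge–Tate weights are arbitrary. Under a parity condition that holds for newforms with trivial character, we obtain the reduction for every Hodge filtration.

## 1. Introduction

Fix a prime $p\ge5$ and put $G=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. A 2-dimensional de Rham representation of $G$ has *supercuspidal type* if its Weil–Deligne representation is irreducible. We calculate reductions of such representations, in all weights, for the wild types induced from the unramified quadratic extension $L/\mathbb Q_p$. These types occur for newforms whose level is exactly divisible by $p^4,p^6,\dots$.

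### 1.1. Main result

Let $v$ be the valuation on $\overline{\mathbb Q}_p$ with $v(p)=1$, and fix a square root $\varpi$ of $p$. Let $\chi:G_L\to\overline{\mathbb Q}_p^\times$ have finite order and let $\sigma\in G\setminus G_L$. We assume that $\chi/\chi^\sigma$ has order $q=p^m>1$ on wild inertia. The representation $W=\mathrm{Ind}_{G_L}^G\chi$ has a basis $w_1$, $w_2=\sigma w_1$, where $G_L$ acts on $w_1$ by $\chi$.

The map $w\otimes x\mapsto xw$ identifies $D_{\rm dR}(W)=(W\otimes_{\mathbb Q_p}\overline{\mathbb Q}_p)^G$ with $W$. For $\mathcal L\in\mathbb P^1(\overline{\mathbb Q}_p)$, let $D_{\mathcal L}\subset D_{\rm dR}(W)$ be the line corresponding to $w_1+\mathcal Lw_2$. For $h\ge1$, set
$$V_{h,\mathcal L}=\{x\in W\otimes B_{\rm cris}\mid \varphi(x)=\varpi^hx,\ \ x\in D_{\mathcal L}\otimes B_{\rm dR}^++W\otimes\mathrm{Fil}^hB_{\rm dR}\}.$$
By [CF], this is a 2-dimensional de Rham representation with Hodge–Tate weights $0,h$. Up to twist, every representation of the same inertial type with distinct weights has this form (compare [GM]). The points $\mathcal L=0,\infty$ give induced representations, so we assume $\mathcal L\ne0,\infty$. Write $\overline V_{h,\mathcal L}$ for the semi-simple reduction.

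Let $\omega$ be the mod $p$ cyclotomic character, and let $\omega_2$ be the character of $G_L$ given by its action on $(-p)^{1/(p^2-1)}$. Choose $c\in\mathbb Z$ with $\overline\chi=\omega_2^{qc}$ on inertia. Put
$$N=hq,\qquad \epsilon=\frac1{p^{m-1}(p-1)},\qquad b_n=N-1-2n-c .$$
For $0<i<N$, put
$$\ell_i=\begin{cases}p^{v(i)}\epsilon&\text{if }q\nmid i,\\ m+1+v\big(j(h-j)\big)&\text{if }i=jq.\end{cases}$$
The *critical valuations* are
$$t_n=\frac12\Big(\sum_{i=n+1}^{N-1}\ell_i-\sum_{i=1}^n\ell_i\Big)-\epsilon\Big(\Big\lfloor\frac{b_n}{p+1}\Big\rfloor+\Big\lceil\frac{b_n}{p+1}\Big\rceil+\frac{2c}{p+1}\Big)\qquad(0\le n<N).$$
We set $t_n=+\infty$ for $n<0$ and $t_n=-\infty$ for $n\ge N$. For $0<n<N$, the difference $t_{n-1}-t_n$ equals $\ell_n-2\epsilon$ if $b_n+1\equiv0\bmod p+1$. It equals $\ell_n-\epsilon$ if $b_n+1\equiv\pm1$, and $\ell_n$ otherwise.

Define
$$I_n=\mathrm{Ind}_{G_L}^G\big(\overline\chi\,\omega_2^{q(n+p(N-n))}\big).$$
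These all have the same determinant. For a unit $\lambda$, let $\mathrm{unr}(\overline\lambda)$ be the unramified character taking arithmetic Frobenius to $\overline\lambda$. Let $R_n(\lambda)$ be the sum of two characters that has determinant $\det I_0$ and contains
$$\omega^{N-1-n-\lfloor b_n/(p+1)\rfloor}\,\mathrm{unr}(\overline\lambda).$$

**Theorem 1.1.** *There are $\gamma_0,\dots,\gamma_{N-1}\in\overline{\mathbb Q}_p$, independent of $\mathcal L$, with $v(\gamma_n)=t_n$ and the following properties. All congruences are modulo $p+1$.*

*(a) Let $0\le n\le N$ and $b_n+1\not\equiv0,\pm1,\pm2$. If $t_n<v(\mathcal L)<t_{n-1}$, then $\overline V_{h,\mathcal L}\cong I_n$.*

*(b) Let $0\le n<N$ and $b_n\not\equiv0,\pm1,\pm2$. If $v(\mathcal L)=t_n$, then $\overline V_{h,\mathcal L}\cong R_n(\mathcal L/\gamma_n)$.*

*(c) Let $-1\le n\le N$ and $b_n\equiv0$. Suppose $t_{n+1}\le v(\mathcal L)\le t_{n-1}$, and put*
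$$\lambda=\frac{\mathcal L}{\gamma_{n+1}}+\frac{\gamma_{n-1}}{\mathcal L},$$
*omitting any term whose index is out of range. Then $\overline V_{h,\mathcal L}\cong R_n(\lambda)$ if $\lambda$ is a unit, and $\overline V_{h,\mathcal L}\cong I_n$ otherwise.*

On inertia, $\det\overline V_{h,\mathcal L}=\omega^{c+N}$. If $c+N$ is odd, every $b_n$ is even. In that case the $t_n$ are non-increasing, the $I_n$ are irreducible, and the three cases cover every $\mathcal L$.

**Corollary 1.2.** *Assume $c+N$ is odd.*

*(a) The reduction $\overline V_{h,\mathcal L}$ is irreducible unless $v(\mathcal L)\in\{t_0,\dots,t_{N-1}\}$.*

*(b) It is $I_0$ for $v(\mathcal L)>t_0$, and this bound is optimal.*

*(c) Let $\overline\rho$ be irreducible and not a twist of $\mathrm{Ind}\,\omega_2$. The set of $\mathcal L$ with reduction $\overline\rho$ is the disjoint union of the annuli $t_n<v(\mathcal L)<t_{n-1}$ for which $I_n\cong\overline\rho$.*

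**Remark 1.3.** If $c+N$ is even, the theorem leaves out the annuli $t_{n+1}<v(\mathcal L)<t_{n-2}$ with $b_n\equiv-1\bmod p+1$. We also do not treat $p\le3$, or wild types induced from ramified quadratic extensions.

Most work on reductions concerns trianguline representations. See [BLZ, BL, BGV] for the crystalline case and [BM, BLL, CG] for the semi-stable case. The results closest in shape to ours are for wild principal series types. Arsovski studied small slopes [Ar]. Liu, Truong, Xiao and Zhao found the slopes with a given very generic reducible reduction [LTXZ], and An used this to count components of deformation rings [An].

For supercuspidal types, Savitt treated the tame case with $h=1$ [Sa]. Colmez, Dospinescu and Nizioł showed that the generic fibre of a supercuspidal deformation ring is the ring of bounded functions on an open subset of $\mathbb P^1$ [CDN]; see also [Ro]. We know of no published determination of these subsets for a wild type. Theorem 1.1 supplies one for our types when $c+N$ is odd.

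### 1.2. Overview of strategy

A semi-simple mod $p$ representation is determined by its restriction to a totally wildly ramified extension. We choose an extension of degree $q$ over which the type becomes tame. The Hodge filtration then poses a Padé interpolation problem at the conjugates of a uniformizer.

A basis of solutions gives a Frobenius matrix on an annulus (Proposition 2.2). This is the analogue of a formula of Bergdall, Levin and Liu [BLL, §2.4]. We make the matrix integral by a variant of the row reduction in [BL, §4].

The main work is to find the exact valuations of the Hankel determinants of the interpolation problem (Theorem 3.1). We place them in a family over the annulus $0<v(z)<1$. Periodic points of a lift of the Galois action, a device from [Lu], force many zeros. Near $v(z)=1$, the family is a small perturbation of the determinants attached to Laguerre polynomials. Concavity then shows that there are no further zeros. Reading valuations from forced zeros is also the principle behind the ghost series of [BP].

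### 1.3. Global context

Let $f$ be a newform of weight $k\geq 2$ on $\Gamma_0(M)$ that is supercuspidal at $p$, with $v(M)=2m+2\ge4$. Its local Galois representation is an unramified twist of some $V_{k-1,\mathcal L_f}$. The residual determinant on inertia is $\omega^{k-1}$ with $k$ even, so Theorem 1.1 applies to every value of $\mathcal L_f$. In particular, if $f$ is residually reducible at $p$, then $v(\mathcal L_f)$ is one of the explicit numbers $t_n$.

## 2. Theoretical background

In this section we express $V_{h,\mathcal L}$ in terms of an interpolation problem.

### 2.1. Notations

Let $\mathcal O$ be the ring of integers of $L$. All coefficients lie in a finite extension $F/\mathbb Q_p$, which we enlarge freely. For a Laurent series $f=\sum f_iu^i$ and $t\in\mathbb R$, put $v_t(f)=\inf_i(v(f_i)+it)$. For a matrix, take the minimum over the entries. We write
$$U_+(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad U_-(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad S_k=\begin{pmatrix}0&1\\u^k&0\end{pmatrix}.$$

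We may change $\sigma$, or twist $W$ by a finite order character that is unramified or has $p$-power order. In Theorem 1.1 this only multiplies the $\gamma_n$ by roots of unity. So we assume that $\sigma$ inverts the $p$-primary part of $\chi$.

That part then cuts out the degree $q$ layer $L_m$ of the anticyclotomic $\mathbb Z_p$-extension of $L$. By class field theory, $L_m/L$ is totally ramified with upper breaks $1,\dots,m$, and $L_m/\mathbb Q_p$ is dihedral. Let $\gamma$ generate $\mathrm{Gal}(L_m/L)$, and let $K$ be the fixed field of a reflection.

The extension $K/\mathbb Q_p$ is totally ramified of degree $q$ and has no non-trivial abelian subextension. Its norm map is therefore surjective. Choose a uniformizer $\pi$ of $K$ whose minimal polynomial $E(u)$ has $E(0)=p$. The roots of $E$ are $\pi_i=\gamma^i\pi$.

Choose compatible $p$-power roots $\pi^\flat$ of $\pi$, and let $G_\infty\subset G_K$ be their stabilizer. This group surjects onto the tame quotient of $G$. Hence restriction to $G_\infty$ preserves and distinguishes semi-simple mod $p$ representations.

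Identify $u$ with $[\pi^\flat]$ and fix a root $u^{1/(p^2-1)}$. Since $\pi^q/(-p)$ is a 1-unit, $G_\infty\cap G_L$ acts on this root by $[\omega_2^q]$. Take $\sigma\in G_\infty$ to be a Frobenius lift fixing the root, and twist so that $\chi(\sigma^2)=1$. Then $\chi=[\omega_2^q]^c$ on $G_{L_m}$.

Replacing $(\chi,\mathcal L)$ by $(\chi^\sigma,\mathcal L^{-1})$ preserves $V_{h,\mathcal L}$ and replaces $c$ by $pc$. Marking the new quantities with a prime, we have
$$b'_{N-1-n}=-b_n-(p+1)c,\qquad t'_{N-1-n}=-t_n,\qquad I'_{N-n}\cong I_n. \tag{2.1}$$
If $p+1$ divides $b_n$, then also $R'_{N-1-n}(\lambda)=R_n(\lambda)$ and $I_{n+1}\cong I_n$.

### 2.2. Frobenius matrices on an annulus

Put $s=\epsilon/2$, so that $s<1/q<ps$. Let $R$ and $R'$ be the rings of Laurent series over $F$ converging on $v(u)=s$ and on $s\le v(u)\le ps$, respectively. The $F$-linear map $\varphi(u)=u^p$ takes $R'$ to $R$. Let $R^\circ\subset R$ consist of the series with integral coefficients.

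Let $\widetilde B$ and $\widetilde B'$ be the period rings of [FF] for the same two ranges of $v(u)$. We say that $A\in\mathrm{GL}_2(R)$ *presents* an $F$-linear representation $V$ of $G_\infty$ if $V\otimes\widetilde B'$ has a $G_\infty$-invariant basis in which $1\otimes\varphi:V\otimes\widetilde B'\to V\otimes\widetilde B$ has matrix $A$. In that case $Z^{-1}A\varphi(Z)$ also presents $V$, for any $Z\in\mathrm{GL}_2(R')$.

**Lemma 2.1.** *If $A\in\mathrm{GL}_2(R^\circ)$ presents $V$, then $V$ has a stable lattice whose reduction corresponds, under Fontaine's equivalence* [Fo]*, to the étale $\varphi$-module with matrix $\overline A$.*

*Proof.* The matrix $A$ defines an étale $\varphi$-module in characteristic zero, and so a lattice in a representation $V'$. Since $A$ is invertible on $0<v(u)\le s$, the comparison isomorphism for $V'$ is overconvergent [KL, Theorem 8.5.3]. Frobenius extends it to $0<v(u)\le ps$. Thus $A$ presents $V'$. The global functions on the Fargues–Fontaine curve are $\mathbb Q_p$, so taking $\varphi$-invariants gives $V\cong V'$. ∎

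### 2.3. Comparison

Put $\alpha_1=-c/(p^2-1)$, $\alpha_2=p\alpha_1$, and $\alpha=\alpha_1-\alpha_2=c/(p+1)$. All the $\pi_i$ lie in the disc $v(u/\pi-1)>0$. On that disc, a fractional power $u^d$ means $\pi^d(u/\pi)^d$, expanded by the binomial series. Here $\pi^d$ is the image of $u^d$ in $\mathbb C_p$.

Lift $\gamma$ to an element $\tilde\gamma$ of wild inertia. Then $\zeta=\chi(\tilde\gamma)^2$ is a primitive $q$-th root of unity. Let $\Psi$ be the function equal to $\zeta^i$ near $\pi_i$. A congruence modulo $E^h$ means agreement to order $h$ at every $\pi_i$. Define
$$\mathcal N=\Big\{\tbinom PQ\in u^{\alpha_1}F[u^{\pm1}]\oplus u^{\alpha_2}F[u^{\pm1}]\ \Big|\ Q\equiv\mathcal L\Psi P\bmod E^h\Big\}.$$
This is a submodule of colength $N$.

**Proposition 2.2.** *If the columns of $B$ form an $F[u^{\pm1}]$-basis of $\mathcal N$, then $\varpi^{-h}B^{-1}S_0\varphi(B)$ presents $V_{h,\mathcal L}$.*

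*Proof.* Let $\iota_0\in F\otimes L$ be the idempotent on which the two actions of $L$ agree, and let $\iota_1=1-\iota_0$. Set $e_1=\iota_0w_1+\iota_1w_2$ and $e_2=\iota_0w_2+\iota_1w_1$. The operator $1\otimes\varphi$ interchanges $e_1$ and $e_2$. The vectors $u^{\alpha_1}e_1$ and $u^{\alpha_2}e_2$ form a basis of
$$\mathcal M=\big(W\otimes L[u^{\pm1/(p^2-1)}]\big)^{G_\infty}.$$

The element $E$ is a uniformizer of $B_{\rm dR}^+$. Put $K'=L_m(\pi^{1/(p^2-1)})$. Hensel's lemma identifies $L[u^{\pm1/(p^2-1)}]/E^h$ with $K'[E]/E^h$ inside $B_{\rm dR}^+/E^h$. Since $G_{K'}$ acts trivially on $W$, we get
$$\mathcal M/E^h\mathcal M=D_{\rm dR}(W)\otimes K[E]/E^h.$$

The maps $w\otimes x\mapsto\tilde\gamma^i(x)w$ account for all embeddings of $K$. They send $e_j$ to $w_j$, and they send $u^d$ to its expansion at $\pi_i$. They send $D_{\mathcal L}$ to the line spanned by $\tilde\gamma^{-i}(w_1+\mathcal Lw_2)$, that is, by $w_1+\mathcal L\zeta^iw_2$. So $\mathcal N$ is the preimage in $\mathcal M$ of $D_{\mathcal L}\otimes K[E]/E^h$.

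The vector bundle of $V_{h,\mathcal L}$ is the modification of $(W,\varpi^{-h}\varphi)$ prescribed by the Hodge filtration [FF, Chapter 10]. Our annulus contains exactly one Frobenius translate of the de Rham point, namely the one with $v(u)=1/q$. Thus $\mathcal N$ spans $V_{h,\mathcal L}\otimes\widetilde B'$ inside $W\otimes\widetilde B'$, and its Frobenius is $\varpi^{-h}\varphi$. ∎

## 3. An explicit determination of Hankel determinants

In this section $\zeta$ may be any primitive $q$-th root of unity, and $\alpha$ any element of $\mathbb Z_{(p)}$. For $d\in\alpha+\mathbb Z$, put
$$\eta_d=\frac{u^{d-2}\,du}{E^h},\qquad \mu_d=\sum_{i=0}^{q-1}\zeta^i\operatorname{Res}_{\pi_i}\eta_d .$$
For $D\in\alpha+\mathbb Z$ and integers $\nu=(\nu_0\ge\dots\ge\nu_{n-1})$, put
$$H_n(D;\nu)=\det(\mu_{D-i+\nu_i-j})_{0\le i,j<n},\qquad H_n(D)=H_n(D;0),\qquad H_0=1.$$
Write $\nu_j^+=(1,\dots,1,0,\dots,0)$ and $\nu_j^-=(0,\dots,0,-1,\dots,-1)$ for the sequences with $j$ non-zero entries.

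Let $\langle d\rangle\in\{1,\dots,p\}$ represent $d$ modulo $p$, and set
$$r(d)=\frac{(p-1)d+\langle d\rangle}p,\qquad \Sigma_n=\sum_{i=1}^n(\ell_i-2\epsilon).$$
Thus $r(d+1)-r(d)$ is $0$ if $p\mid d$, and is $1$ otherwise.

**Theorem 3.1.** *Let $1\le j\le n\le N$.*

*(a) $v(\mu_d)=\epsilon\,r(d)-\frac{3h}2-\epsilon-\frac12\Sigma_{N-1}$.*

*(b) $v(H_n(D))=\sum_{i=0}^{n-1}\big(v(\mu_{D-i})+\Sigma_i\big)$.*

*(c) We have $v\big(H_n(D;\nu_j^-)/H_n(D)\big)\ge-j\epsilon$ and $v\big(H_n(D;\nu_j^+)/H_n(D)\big)\ge j\epsilon/2$. When $j=1$ and $p\mid D$, the last bound is to be replaced by $0$.*

For $h=1$ the $\mu_d$ are Lagrange resolvents. The minimal valuation of the resolvent of an integer of $L_m$ was found by Burungale, Kobayashi and Ota [BKO].

### 3.1. Periodic points

The first break of $L_m/L$ is $1$. So there is a polynomial $g=u+a_2u^2+a_3u^3+\cdots\in\mathcal O[u]$ with $a_2\in\mathcal O^\times$ and $g(\pi)=\gamma\pi$. Write $g^j$ for its iterates.

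We use the following result of Lindahl and Rivera-Letelier [LR, §3.2 and Theorem E]. *If $g^p-u$ has Weierstrass degree $p+2$, then $a_3-a_2^2$ is a unit, and $g^{p^k}-u$ has Weierstrass degree $2+p+\dots+p^k$ for all $k$.*

**Lemma 3.2.** *The element $a_3-a_2^2$ is a unit. For each $k\ge1$ there is an Eisenstein polynomial $E_k\in\mathcal O[u]$ of degree $p^k$ whose roots form one cycle of $g$, and $E_m=E$. The multiplier $\kappa_k$ of this cycle satisfies $v(\kappa_k-1)=k+1$.*

*Proof.* Each quotient $(g^{ij}-u)/(g^i-u)$ lies in $\mathcal O[[u]]$ and has constant term $j$. If $m=1$, then $(g^p-u)/(g-u)$ is divisible by $E$, so it is a unit multiple of $E$. If $m\ge2$, the second lower break is $p+1$, so $g^p(\pi)-\pi$ has $\pi$-adic valuation $p+2<q$. In both cases $g^p-u$ has Weierstrass degree $p+2$.

By the cited result, for $p\nmid j$ we have
$$g^{jp^k}-u=u^2E_1\cdots E_k\cdot(\text{unit}),$$
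with $E_k$ Eisenstein of degree $p^k$. The roots of $E_k$ have exact period $p^k$. Comparing valuations of roots gives $E_m=E$.

Let $x$ be a root of $E_k$, and put $\delta_l=(2+p+\dots+p^l)/p^k$, with $\delta_0=2/p^k$. Then $v(g^j(x)-x)=\delta_{v(j)}$ for $0<j<p^k$. Differentiating the factorization at $x$ gives
$$v(\kappa_k-1)=\delta_{k-1}+\sum_{0<j<p^k}\delta_{v(j)}=p^k\delta_0+\sum_{l=1}^{k-1}p^{k-l}(\delta_l-\delta_{l-1})=k+1.\qquad∎$$

### 3.2. A family of moments

The quotient $(E\circ g)/E$ lies in $1+u^2\mathcal O[[u]]$ and is congruent to $(g/u)^q$ modulo $p$. Its $u^2$-coefficient is $a_2E'(0)/p$, so
$$E'(0)\equiv0\bmod p^2. \tag{3.1}$$
We have $g^*\eta_d=\sum_{j\ge0}c_j(d)\eta_{d+j}$, where
$$\sum_jc_j(d)u^j=(g/u)^{d-2}\,g'\cdot\big(E/(E\circ g)\big)^h\in\mathcal O[[u]].$$
Expanding gives $c_0(d)=1$ and $c_1(d)=a_2d$. Modulo $p$, we have $c_2(d)\equiv0$ if $d\equiv-1$, and $c_2(d)\equiv a_3-a_2^2$ if $d\equiv0$.

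If a continuous functional $\mu$ satisfies $\mu\circ g^*=(1+z)\mu$, then its values $\mu_d=\mu(\eta_d)$ satisfy
$$z\mu_d=\sum_{j\ge1}c_j(d)\mu_{d+j}\qquad(d\in\alpha+\mathbb Z). \tag{3.2}$$
Let $\Lambda=\mathcal O[[z,z']]/(zz'-p)$. Its elements are functions bounded by $1$ on the annulus $0<v(z)<1$.

**Lemma 3.3.** *There are units $\theta_d\in\Lambda$ such that $\mu_d(z)=z^{r(d)-r(\alpha)}\theta_d$ solves (3.2). At any point $z$ of the annulus, every solution with $v(\mu_d)-r(d)v(z)$ bounded below is a multiple of this one.*

*Proof.* In terms of the $\theta_d$, the equations are
$$\theta_d-\sum_{j\ge1}c_j(d)z^{r(d+j)-r(d)-1}\theta_{d+j}=0.$$
The exponent is negative only when $j=1$ and $p\mid d$, and that coefficient is $a_2(d/p)z'$. So all coefficients lie in $\Lambda$. Modulo the maximal ideal, the left-hand sides become
$$\theta_d-a_2d\,\theta_{d+1}\quad(p\nmid d),\qquad\qquad\theta_d-(a_3-a_2^2)\theta_{d+2}\quad(p\mid d).$$
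Each links two indices with unit coefficients, and the links form a tree with vertex set $\alpha+\mathbb Z$.

Consider the map $\prod_d\Lambda\to(\prod_d\Lambda)\times\Lambda$ that records the left-hand sides together with $\theta_\alpha$. By the tree structure, it is bijective on each graded piece for the maximal ideal. Hence it is bijective. The preimage of $(0,1)$ consists of units. At a point $z$, the same reduction shows that the map is injective on bounded sequences. ∎

For $k\ge1$, put $h_k=h$ if $k=m$, and $h_k=0$ otherwise. Let $\tilde\kappa_k=\exp(p^{-k}\log\kappa_k)$, so that $v(\tilde\kappa_k-1)=1$. For $i\ge1$, define
$$f_i(z)=\prod_{k=1}^{v(i)}\ \prod_{\xi}\big(1+z-\xi\,\tilde\kappa_k^{\,i/p^k-h_k}\big),\qquad \Delta_n=\prod_{i=1}^{n-1}f_i^{\,n-i},$$
where $\xi$ runs over the primitive $p^k$-th roots of unity. A root determines $k$ through its valuation, and then determines $i$. So the roots of all the $f_i$ are distinct.

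**Lemma 3.4.** *(a) Every $n\times n$ minor $H_n(D;\nu)$ formed from the $\mu_d(z)$ is divisible by $\Delta_n$ as an analytic function on the annulus.*

*(b) Let $z_0=\zeta^{-1}-1$. The moments in Theorem 3.1 are a non-zero multiple of $(\mu_d(z_0))_d$, and $v(f_i(z_0))=\ell_i-\epsilon$ for $0<i<N$.*

*Proof.* Let $\Omega=\bigcup_d\mathcal O_F[[u]][1/p]\,\eta_d$, and let $i=jp^k$. The space $\Omega/E_k^j\Omega$ has dimension $i$. Its subspace $E_k^{j-1}\Omega/E_k^j\Omega$ is a sum of $p^k$ lines that $g^*$ permutes cyclically. On this subspace $(g^*)^{p^k}$ acts by $\kappa_k^{j-h_k}$.

Hence, for $1+z=\xi\tilde\kappa_k^{j-h_k}$, there is a non-zero functional on $\Omega/E_k^j\Omega$ with eigenvalue $1+z$. Its moments satisfy $v(\mu_d)\ge d/p^k-O(1)$, while $r(d)v(z)=d/p^k+O(1)$. By Lemma 3.3, they are proportional to the $\mu_d(z)$.

These moments satisfy a linear recurrence of order $i$. So at this point each $n\times n$ submatrix has corank at least $n-i$, and its determinant vanishes to at least that order. This proves (a).

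The functional $\sum\zeta^i\operatorname{Res}_{\pi_i}$ is non-zero, factors through $\Omega/E^h\Omega$, and has eigenvalue $\zeta^{-1}$. The same argument gives the first claim in (b).

Finally, $v(z_0)=\epsilon$. In $v(f_i(z_0))$, a level $k<m$ contributes $(p^k-p^{k-1})\epsilon$. This settles the case $q\nmid i$. Now let $i=jq$. Each of the $v(j)$ levels $k>m$ contributes $1$. The factor with $\xi=\zeta^{-1}$ contributes $1+v(h-j)$. The remaining factors contribute $m-\epsilon$, because the derivative of $X^q-1$ at $\zeta^{-1}$ has valuation $m$. ∎

### 3.3. Comparison with Laguerre moments

**Proposition 3.5.** *Let $t=v(z)\in(3/4,1)$, and form the minors from the $\mu_d(z)$. Then*
$$v(H_n(D))=\sum_{i=0}^{n-1}\big(v(\mu_{D-i}(z))-it+v(i!)\big),$$
*and the bounds in Theorem 3.1(c) hold with $t$ in place of $\epsilon$.*

*Proof.* **Step 1: a first order recurrence.** Since $t(p-1)/p>1/2$, the moments define a continuous functional $\mu$ on the forms $f\eta_d$ with $f$ convergent on $v(u)\ge1/2$. The operator $g^*-1$ raises $v_{1/2}$ by at least $1/2$. Hence $\log g^*$ converges, and $\mu\circ\log g^*=\tau\mu$, where $\tau=\log(1+z)$ has valuation $t$.

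The operator $\log g^*$ is the Lie derivative along $X\,d/du$, where
$$X=\sum_{i\ge1}\frac{(-1)^{i-1}}i(g^*-1)^i(u)=a_2u^2+(a_3-a_2^2)u^3+\cdots.$$
For $j\ge1$, the $u^{j+2}$-coefficient of $X$ has valuation at least $-\lfloor\log_p(j+1)\rfloor\ge(1-j)/3$. Thus $v_{1/3}(X/a_2u^2-1)\ge1/3$. Inverting, we can write
$$\frac1X=\frac1{a_2u^2}+\frac\rho u+\phi',\qquad \phi=\sum_{i\ge1}\phi_iu^i,\qquad v(\phi_i)\ge-\frac i3-v(i),$$
where $\rho=1-a_3/a_2^2$ is a unit. Since $p\ge5$, we get $v_{1/2}(\tau\phi)\ge t-1/6>1/2$. By (3.1), $v_{1/2}(E/p-1)\ge1$. Therefore
$$J=(E/p)^{-h}e^{-\tau\phi}=1+\sum_{j\ge1}J_ju^j\qquad\text{satisfies}\qquad v(J_j)>\frac{1-j}2. \tag{3.3}$$

Put $\mu_d^0=\mu(J^{-1}\eta_d)$, so that $\mu_d=\sum_{j\geq 0}J_j\mu^0_{d+j}$. Applying the eigenvalue relation to the form $u^de^{\tau\phi}du/X$ gives
$$(d-\tau\rho)\,\mu^0_{d+1}=(\tau/a_2)\,\mu_d^0 .$$
In particular, $v(\mu_d^0)-t\,r(d)$ is constant.

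**Step 2: the model minors.** Let $H^0_n(D;\nu)$ be the minors formed from $\mu^0$, and put $d_i=D-i+\nu_i$. The ratio $\mu^0_{d-j}/\mu_d^0$ is $(a_2/\tau)^j$ times a monic polynomial of degree $j$ in $d$. Thus
$$H_n^0(D;\nu)=\pm(a_2/\tau)^{n(n-1)/2}\prod_i\mu^0_{d_i}\prod_{i<i'}(d_i-d_{i'}). \tag{3.4}$$
The last product is divisible by $\prod_{i<n}i!$, and equals it when $\nu=0$. Hence
$$v\big(H^0_n(D;\nu)/H^0_n(D)\big)\ge t\,e(\nu),\qquad e(\nu)=\sum_i\big(r(d_i)-r(D-i)\big).$$

We claim that if $\nu$ is a partition, then
$$t\,e(\nu)\ge(|\nu|-1)/2. \tag{3.5}$$
Call a box $(i,l)$ with $0\le l<\nu_i$ *bad* if $p\mid D-i+l$, and *good* otherwise. Then $e(\nu)$ counts the good boxes. At most one bad box has $i+l\le1$.

To every other bad box assign two good boxes. Take its left and upper neighbours if $i,l\ge1$, and otherwise the two boxes preceding it in the first row or column. No box is used twice, because $0,\pm1,\pm2$ are distinct modulo $p$. So $e(\nu)\ge\frac23(|\nu|-1)$, and (3.5) follows from $t>3/4$.

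**Step 3: the perturbation.** Expand each row of $H_n(D;\nu)$ using $\mu_d=\sum J_j\mu^0_{d+j}$. The terms are indexed by $\mathbf k\in\mathbb Z_{\ge0}^n$. A non-zero term has the form $\pm\prod_iJ_{k_i}\cdot H_n^0(D;\nu')$, where $\nu'\ge\nu$ entrywise and $|\nu'|=|\nu|+|\mathbf k|$. For $\mathbf k\ne0$, (3.3) gives $v(\prod J_{k_i})>(1-|\mathbf k|)/2$. We measure all valuations relative to $H^0_n(D)$.

If $\nu$ is a partition, (3.5) shows that every term with $\mathbf k\ne0$ has valuation greater than $|\nu|/2$. For $\nu=0$, this gives $v(H_n(D))=v(H_n^0(D))$. The case $n=1$ says that $v(\mu_d)=v(\mu^0_d)$, so (3.4) yields the stated formula.

For $\nu=\nu_j^+$, only the term $\mathbf k=0$ remains to be checked. We have $e(\nu_j^+)\ge j/2$, except when $j=1$ and $p\mid D$, where $e=0$.

For $\nu=\nu_j^-$, the term $\mathbf k=0$ has valuation at least $-jt$. In any other term, $\nu'$ has some number $j'\le j$ of entries equal to $-1$. Its remaining entries form a partition of $|\mathbf k|-j+j'$. So the valuation of the term exceeds
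$$\frac{1-|\mathbf k|}2+\frac{|\mathbf k|-j+j'-1}2-j't\ \ge\ -jt.\qquad∎$$

### 3.4. Proof of Theorem 3.1

Call a Laurent series $f(z)$ on $0<v(z)<1$ *moderate* if $v_t(f)\ge-Ct$ for some constant $C$. Elements of $\Lambda[1/z]$ are moderate, and so are their analytic quotients by $\Delta_n$.

The function $t\mapsto v_t(f)$ is concave. So if $f$ is moderate and $v_t(f)\ge\beta t$ on $(3/4,1)$, the same bound holds on $(0,1)$. If equality holds on $(3/4,1)$, concavity also gives the reverse bound. In that case $v(f(z))=\beta v(z)$ at every point.

For $v(z)>3/4$ we have $v(f_i(z))=v(i)$, and so $v(\Delta_n(z))=\sum_{i<n}v(i!)$. Apply the preceding paragraph to $H_n(D)/\Delta_n$, using Lemmas 3.3 and 3.4 and Proposition 3.5. At every point of the annulus, we obtain
$$v\big((H_n(D)/\Delta_n)(z)\big)=\sum_{i=0}^{n-1}\big(v(\mu_{D-i}(z))-i\,v(z)\big).$$
At $z_0$, Lemma 3.4(b) turns this into part (b).

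It also follows that each $H_n(D;\nu)/H_n(D)$ is analytic and moderate. The bounds of Proposition 3.5 therefore extend to $z_0$. This is part (c).

By Lemmas 3.3 and 3.4, $v(\mu_d)=\epsilon r(d)+C$ for some constant $C$. Up to sign, $H_N(D)$ is the determinant of multiplication by $\Psi u^{D-2N}$ on $F[u]/E^h$. Its valuation is therefore $N(D-2N)/q$. Compare this with part (b), using $\ell_i=\ell_{N-i}$ and $\epsilon(p-1)/p=1/q$. After division by $N$, we get
$$C+\frac1q\Big(D-\frac{N-1}2\Big)+\epsilon\,\frac{p+1}{2p}+\frac12\Sigma_{N-1}=\frac{D-2N}q .$$
Solving for $C$ gives part (a). ∎

## 4. Descent and reductions

We return to the $\zeta$ and $\alpha$ of Section 2.3. For each $n$ we construct a basis of $\mathcal N$, and we show that it yields an integral Frobenius matrix in the corresponding range of $\mathcal L$.

### 4.1. Preparing for descent

For a polynomial $P$ with leading coefficient $P^+$ and $P(0)\neq0$, write
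$$P^{\rm out}=P/(P^+u^{\deg P}),\qquad P^{\rm in}=P/P(0).$$
Let $0\le n<N$ and $d\in\alpha+\mathbb Z$. A *Padé pair of type $(n,d)$* is a non-zero pair of polynomials $(P,Q)$ such that
$$\deg P\le n,\qquad\deg Q\le N-1-n,\qquad Q\equiv\mathcal L\Psi u^dP\bmod E^h .$$

**Lemma 4.1.** *Put $D=d+2n+2$. A Padé pair of type $(n,d)$ exists, is unique up to a scalar, and attains both degree bounds. With a suitable scaling,*
$$P^+=\pm H_n(D-2),\qquad P(0)=\pm H_n(D-1),$$
$$Q^+=\pm\mathcal LH_{n+1}(D),\qquad Q(0)=\pm p^h\mathcal LH_{n+1}(D-1).$$
*Moreover:*

*(a) $v_{ps}(P^{\rm in}-1)$ and $v_{ps}(Q^{\rm in}-1)$ are at least $(p-2)s$.*

*(b) $v_s(P^{\rm out})\ge0$ unless $D\equiv2\bmod p$, and $v_s(Q^{\rm out})\ge0$ unless $D\equiv0\bmod p$. In the exceptional cases the bound is $-s$.*

*Proof.* Given $P=\sum_{i\leq n}p_iu^i$, let $Q$ be the representative of $\mathcal L\Psi u^dP$ of degree less than $N$. The residues of $u^jQ\,du/E^h$ at the roots of $E$ sum to $\mathcal L\sum_ip_i\mu_{d+2+i+j}$.

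By the residue theorem, $\deg Q\le N-1-n$ if and only if this sum vanishes for $0\le j<n$. In that case the sum equals the $u^{N-1-n}$-coefficient of $Q$ for $j=n$, and equals $-Q(0)/p^h$ for $j=-1$. The Hankel determinants are non-zero by Theorem 3.1, so Cramer's rule gives the first assertions. It also gives
$$\frac{p_{n-j}}{p_n}=\pm\frac{H_n(D-2;\nu_j^+)}{H_n(D-2)},\qquad \frac{p_j}{p_0}=\pm\frac{H_n(D-1;\nu_j^-)}{H_n(D-1)}.$$
The estimates for $P$ now follow from Theorem 3.1(c), since $\epsilon=2s$.

For $Q$, note that $(Q,P)$ is a Padé pair of type $(N-1-n,-d)$ for $(\mathcal L^{-1},\zeta^{-1},-\alpha)$. Its value of $D$ is congruent to $2-D$ modulo $p$. ∎

Now fix $0\le n\le N$. Write
$$b_n=(p+1)j+p-k\quad\text{with }0\le k\le p,$$
and assume $k\ge1$. Put
$$d=j+\alpha,\qquad D=d+2n+2,\qquad\beta=c+n+p(j+1).$$
Then $D\equiv k+1\bmod p$ and $\beta-k=N-1-n-j$. Define $\Phi(M)=S_k\varphi(M)S_k^{-1}$. Explicitly,
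$$\Phi(M)=\begin{pmatrix}\varphi(M_{22})&u^{-k}\varphi(M_{21})\\u^k\varphi(M_{12})&\varphi(M_{11})\end{pmatrix}.$$

Let $(P_1,Q_1)$ and $(P_2,Q_2)$ be Padé pairs of types $(n,d)$ and $(n-1,d+1)$. If $n=N$, take the first pair to be $(E^h,0)$. If $n=0$, take the second to be $(0,E^h)$. The polynomial $E^h$ satisfies the non-exceptional estimates of Lemma 4.1, because $s<1/q<\epsilon$. The exceptions in Lemma 4.1(b) can occur only as follows:
$$P_1\text{ if }k=1,\qquad P_2\text{ if }k=2,\qquad Q_1\text{ if }k=p-1,\qquad Q_2\text{ if }k=p. \tag{4.1}$$

**Proposition 4.2.** *The representation $V_{h,\mathcal L}$ is presented by $u^{-\beta}B_{\rm out}^{-1}\Phi(B_{\rm in})S_k$, where*
$$B_{\rm out}=\begin{pmatrix}P_1^{\rm out}&xu^{-1}P_2^{\rm out}\\yQ_1^{\rm out}&Q_2^{\rm out}\end{pmatrix},\qquad B_{\rm in}=\begin{pmatrix}P_1^{\rm in}&x'P_2^{\rm in}\\y'uQ_1^{\rm in}&Q_2^{\rm in}\end{pmatrix}$$
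*and $\det B_{\rm out}=E^h/u^N$. The scalars $y,y'$ are constant multiples of $\mathcal L$, and $x,x'$ are constant multiples of $\mathcal L^{-1}$. They satisfy*
$$v(y)=v(\mathcal L)-t_n,\qquad v(x)=t_{n-1}-v(\mathcal L),\qquad v(y')\ge v(y)-\epsilon,\qquad v(x')\ge v(x)-\epsilon .$$
*If $k=p$, then $v(y')=v(y)$. It is understood that $x=x'=0$ if $n=0$, and $y=y'=0$ if $n=N$.*

*Proof.* The columns of
$$B=\begin{pmatrix}u^{\alpha_1}&0\\0&u^{\alpha_2-j-1}\end{pmatrix}\begin{pmatrix}P_1&P_2\\uQ_1&Q_2\end{pmatrix}$$
lie in $\mathcal N$. The polynomial $P_1Q_2-uP_2Q_1$ has degree $N$ and is divisible by $E^h$, so it equals $P_1^+Q_2^+E^h$. Hence the columns form a basis.

Scale the second pair so that $Q_2(0)=\varpi^hP_1^+$. Evaluating the determinant at $0$ gives $P_1(0)=\varpi^hQ_2^+$. Proposition 2.2 now gives the stated matrix, with
$$y=\varpi^h\frac{Q_1^+}{P_1(0)},\quad y'=\varpi^{-h}\frac{Q_1(0)}{P_1^+},\quad x=\varpi^h\frac{P_2^+}{Q_2(0)},\quad x'=\varpi^{-h}\frac{P_2(0)}{Q_2^+}.$$
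Put $a=v(\mathcal L)+h/2$. By Lemma 4.1 and Theorem 3.1(b),
$$v(y)=a+v(\mu_D)+\Sigma_n,\qquad v(y')=a+v(\mu_{D-1})+\Sigma_n,$$
$$-v(x)=a+v(\mu_{D-2})+\Sigma_{n-1},\qquad -v(x')=a+v(\mu_{D-1})+\Sigma_{n-1}.$$
The claims about $x'$ and $y'$ follow from Theorem 3.1(a).

Next, $(p+1)D=N+2pn+p+1+k$. Writing $[\,\cdot\,]$ for an indicator, we find
$$r(D)=2d+2n+3-N/p-[k=p],\qquad r(D-2)=2d+2n+1-N/p+[k=1].$$
Substitute this into Theorem 3.1(a), and use $\epsilon N(1-1/p)=h$. The result is
$$v(y)-v(\mathcal L)=\epsilon\big(2d+1-[k=p]\big)-\tfrac12\Big(\sum_{i>n}\ell_i-\sum_{i\le n}\ell_i\Big)=-t_n,$$
$$-v(x)-v(\mathcal L)=\epsilon\big(2d+1+[k=1]\big)-\tfrac12\Big(\sum_{i\ge n}\ell_i-\sum_{i<n}\ell_i\Big)=-t_{n-1}.\qquad∎$$

### 4.2. Descent

**Lemma 4.3.** *Suppose $V$ is presented by $u^{-\beta}A_0(1+\delta)S_k$, where*
$$A_0\in\mathrm{GL}_2(R^\circ),\qquad v_s(A_0^{\pm1})\ge0,\qquad v_s(\delta)>\Big\lfloor\frac k{p-1}\Big\rfloor s .$$
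*Then $V$ has a stable lattice whose reduction has Frobenius matrix $u^{-\beta}\overline A_0S_k$.*

*Proof.* Put $i_0=\lfloor k/(p-1)\rfloor$ and $a=v_s(\delta)$. Write $A_0(1+\delta)=(1+M)A_0$, so that $v_s(M)\ge a$. Split $M=M_-+M_+$ into the terms of degree at most $i_0$ and the terms of degree greater than $i_0$. Since $(p-1)(i_0+1)-k\ge1$, we have $v_s(\Phi(M_+))\ge v_s(M_+)+s$.

Changing basis by $Z=1+M_+$ replaces $1+M$ by
$$(1+Z^{-1}M_-)\big(1+A_0\Phi(M_+)A_0^{-1}\big).$$
The new $M$ still has valuation at least $a$. It differs from $M_-$ by a matrix of valuation at least $v_s(M_+)+\min(a,s)$.

Repeat this step. The changes of basis are power series in $u$, so their product converges in $\mathrm{GL}_2(R')$. In the limit, $M$ has only terms of degree at most $i_0$, and $v_s(M)>i_0s$. Its coefficients thus lie in the maximal ideal, and $1+M\in\mathrm{GL}_2(R^\circ)$. Now apply Lemma 2.1. ∎

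**Lemma 4.4.** *Let $C\in\mathrm{SL}_2(\overline{\mathbb F}_p)$. The semi-simple representation attached to $u^{-\beta}CS_k$ is $R_n(-C_{21})$ if $C_{21}\ne0$, and is $I_n$ if $C_{21}=0$.*

*Proof.* Suppose $C_{21}=0$. After rescaling a basis vector, $C$ is upper unipotent. The product $Z=C\,\Phi(C)\,\Phi^2(C)\cdots$ converges $u$-adically and satisfies $Z=C\Phi(Z)$. So we may take $C=1$.

As in the proof of Proposition 2.2, the monomial matrix $u^{-\beta}S_k$ belongs to the representation induced from $(\omega_2^q)^{\beta+p(\beta-k)}$. This is $I_n$, because $\beta+p(\beta-k)=c+n+p(N-n)$.

Suppose $C_{21}\ne0$. Modulo $u$, the matrix $CS_k$ has an eigenvector with eigenvalue $C_{21}$. Iterating Frobenius lifts it to an eigenvector over the power series ring. The rank one quotient has Frobenius $-C_{21}^{-1}u^{k-\beta}$, which corresponds to $\omega^{\beta-k}\mathrm{unr}(-C_{21})$. The determinant does not depend on $C$, so it is $\det I_n$. ∎

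### 4.3. Proof of Theorem 1.1

We use the following observation twice. Suppose a matrix has entries in $F[u^{-1}]$, has $v_s\ge0$, and has determinant $E^h/u^N$. Then it lies in $\mathrm{GL}_2(R^\circ)$, its inverse has $v_s\geq0$, and it is congruent to its constant term. This holds because $v_s(E^h/u^N-1)>0$.

*Parts (a) and (b).* In (a) we have $3\le k\le p-2$. Both $v(x)$ and $v(y)$ are positive, and their sum is at least $2s$. By the symmetry (2.1), we may assume $v(x)\ge s$. In (b) we have $2\le k\le p-3$, with $v(y)=0$ and $v(x)\ge2s$.

In both cases, Lemma 4.1(b) and (4.1) give $v_s(B_{\rm out})\ge0$. The diagonal entries of $\Phi(B_{\rm in})-1$ have $v_s\ge(p-2)s$. The valuations of its off-diagonal entries are at least
$$v(y)+(p-k-2)s>0\qquad\text{and}\qquad v(x)+(k-2)s>0.$$
Since $k<p-1$, Lemma 4.3 applies with $A_0=B_{\rm out}^{-1}$, whose reduction is $U_-(-\overline y)$. Lemma 4.4 gives $I_n$ in case (a) and $R_n(y)$ in case (b). In case (b), set $\gamma_n=\mathcal L/y$.

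*Part (c).* First suppose $0\le n\le N$ and $t_n\le v(\mathcal L)\le t_{n-1}$. Then $k=p$ and $D\equiv1\bmod p$. The scalars $x,y,y'$ are integral, and
$$\Phi(B_{\rm in})=U_+(y')(1+\delta)\qquad\text{with}\qquad v_s(\delta)\ge(p-2)s>s.$$

Put $B^\flat=B_{\rm out}U_+(-x/u)$. We claim that $v_s(B^\flat)\ge0$. This is clear for the first column, and for the whole matrix if $n=0$. For $n\ge1$, the pair
$$(P_3,Q_3)=(uP_2-xP_1,\ Q_2-xQ_1)$$
is a Padé pair of type $(n-1,d)$ with $Q_3^+=Q_2^+$. It is not exceptional in Lemma 4.1(b), since $D-2\equiv-1\bmod p$. The second column of $B^\flat$ has entries $x(P_3^+/P_2^+)u^{-2}P_3^{\rm out}$ and $Q_3^{\rm out}$. By Lemma 4.1 and Theorem 3.1,
$$v\Big(\frac{P_3^+}{P_2^+}\Big)=v\Big(\frac{H_{n-1}(D-4)\,H_n(D-1)}{H_n(D-2)\,H_{n-1}(D-3)}\Big)=v\Big(\frac{\mu_{D-1}}{\mu_{D-3}}\Big)-v\Big(\frac{\mu_{D-1-n}}{\mu_{D-2-n}}\Big)\ge2\epsilon-\epsilon=2s.$$
This proves the claim.

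Change basis by $U_+(-x/u)$, noting that $\Phi(U_+(-x/u))=U_-(-x)$. We find that $V_{h,\mathcal L}$ is presented by
$$u^{-\beta}(B^\flat)^{-1}U_+(y')(1+\delta)U_-(-x)S_p .$$
Lemma 4.3 applies with $A_0=(B^\flat)^{-1}U_+(y')U_-(-x)$, which is congruent to $U_-(-y)U_+(y')U_-(-x)$. By Lemma 4.4, the conclusion of (c) holds with
$$\lambda_1=x+y(1-xy')$$
in place of $\lambda$. Put $\gamma_{n-1}=x\mathcal L$. Then $\lambda_1=\gamma_{n-1}/\mathcal L+\theta\mathcal L$ for a constant $\theta$ with $v(\theta)\ge-t_n$.

If $n=N$, then $\theta=0$ and we are done. The case $n=-1$ follows from this one by (2.1).

Now let $0\le n<N$. On the range $t_{n+1}\le v(\mathcal L)\le t_n$, symmetry gives the conclusion with $\lambda_2=\mathcal L/\gamma_{n+1}+\theta'/\mathcal L$, where $v(\gamma_{n+1})=t_{n+1}$ and $v(\theta')\ge t_n$.

The two characters of $R_n(\lambda)$ differ on inertia, and $I_n$ is irreducible. So $\overline\lambda_1=\overline\lambda_2$ for every $\mathcal L$ of valuation $t_n$. Comparing coefficients on that circle gives
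$$v(\theta-\gamma_{n+1}^{-1})>-t_n\qquad\text{and}\qquad v(\theta'-\gamma_{n-1})>t_n,$$
with out-of-range terms read as $0$. Hence $\lambda_1$ and $\lambda_2$ are congruent to $\lambda$ on their respective ranges.

Part (b) fixes $\gamma_i$ when $b_i\not\equiv0,\pm1,\pm2$, and part (c) fixes it exactly once when $b_i\equiv\pm2$. The remaining $\gamma_i$ do not occur in the statement and may be chosen freely with valuation $t_i$. ∎
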